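\documentclass[12pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\half}{\tfrac12}

\begin{document}

\title{Sink-free digraphs without small quasi-kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quasi-kernel of a digraph is a stable set that can be reached from every vertex by a directed path with at most two arcs. Unlike kernels, quasi-kernels always exist. In 1976, P.~L.~Erd\H{o}s and Sz\'ekely conjectured that every sink-free digraph has a quasi-kernel containing at most half of its vertices. We disprove this conjecture: there are arbitrarily large sink-free oriented graphs whose quasi-kernels all contain more than a fraction $\frac12+10^{-5}$ of the vertices. We also disprove Spiro's large quasi-kernel conjecture, already for oriented graphs with stability number two. Both results come from one explicit weighted digraph, made of eight circular tournaments, whose analysis can be checked by hand. We further show that counterexamples can be strongly connected with arbitrarily large minimum degree, and that deciding whether a sink-free digraph satisfies the Erd\H{o}s--Sz\'ekely bound is NP-complete.
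\end{abstract}

\maketitle

\section{Introduction}

In a digraph $D=(V,A)$, a vertex $u$ \emph{absorbs} a vertex $v$ if $(v,u)\in A$. For $Q\subseteq V$, we write $N^-[Q]$ for the set of vertices that belong to $Q$ or are absorbed by a vertex of $Q$. A set of pairwise non-adjacent vertices is \emph{stable}, and a stable set $Q$ with $N^-[Q]=V$ is a \emph{kernel}. Kernels exist only under additional hypotheses. A central example is the theorem of Boros and Gurvich~\cite{BorosGurvich}, which provides one in each clique-acyclic orientation of a perfect graph. Even then, finding it is a delicate matter: Pass-Lanneau, Igarashi, and Meunier~\cite{PIM} gave polynomial algorithms for several classes of perfect graphs, and Cs\'aji~\cite{Csaji} recently proved the general problem to be PPAD-hard.

Both difficulties disappear if absorption may take two steps. A \emph{quasi-kernel} is a stable set $Q$ such that from every vertex there is a directed path of length at most two to $Q$. Chv\'atal and Lov\'asz~\cite{ChvatalLovasz} showed, by a polynomial algorithm, that every digraph has one. The main question is then how small it can be. A \emph{sink}, i.e., a vertex with no out-neighbor, belongs to every quasi-kernel. The \emph{small quasi-kernel conjecture}, formulated by P.~L.~Erd\H{o}s and Sz\'ekely in 1976 (see~\cite{ErdosSzekely} and the survey~\cite{Survey}), asserts that every sink-free digraph with $n$ vertices has a quasi-kernel of size at most $n/2$. Spiro~\cite{Spiro} showed that it implies the following \emph{large quasi-kernel conjecture}: every digraph with $n$ vertices has a quasi-kernel $Q$ with $|N^-[Q]|\geq n/2$. (Some of the papers cited here use the opposite direction for all arcs.)

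The small quasi-kernel conjecture has been confirmed for semicomplete multipartite, quasi-transitive, and locally semicomplete digraphs~\cite{HeardHuang}, for orientations of $4$-colorable graphs~\cite{KLS}, for anti-claw-free digraphs~\cite{AGGYZ}, and for digraphs whose vertex set splits into a tournament and a stable set~\cite{NSS} (see also~\cite{Split}). It holds for digraphs with a kernel~\cite{vanHulst}, and hence in the setting of the Boros--Gurvich theorem. For arbitrary digraphs, the known bounds are much weaker. Following work of Rutschmann~\cite{Rutschmann}, Spiro~\cite{SpiroEquiv} obtained $n-\Omega(n^{3/4})$ for the first problem and $\Omega(n^{2/3})$ for the second; see~\cite{Step} for subsequent progress, and~\cite{ALP,AGLM} for relations between the two problems.

We show that both conjectures are false. An \emph{oriented graph} is a digraph with no loop and no pair of opposite arcs. The \emph{stability number} is the maximum size of a stable set. In all statements, $n$ is the number of vertices.

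\begin{theorem}\label{thm:small}
There are arbitrarily large sink-free oriented graphs in which every quasi-kernel has more than $(\frac12+10^{-5})n$ vertices.
\end{theorem}

\begin{theorem}\label{thm:large}
There are arbitrarily large oriented graphs with stability number two in which every quasi-kernel $Q$ satisfies $|N^-[Q]|<(\frac12-10^{-5})n$.
\end{theorem}

The stability number in Theorem~\ref{thm:large} cannot be lowered, since a vertex of maximum in-degree in a tournament is a quasi-kernel meeting the conjectured bound. Moreover, every digraph has a \emph{stable set} $Q$ with $|N^-[Q]|\geq n/2$~\cite[Lemma~4.1]{Spiro}, so it is the requirement on paths of length two that causes the failure. The version of the small quasi-kernel conjecture with sinks, due to Kostochka, Luo, and Shan~\cite{KLS}, and the sharp version of the large one~\cite{Spiro,ALP} are refuted as well. We have not tried to optimize the constant $10^{-5}$. Whether the two conjectures become true when $\frac12$ is replaced by other constants in $(0,1)$ remains open.

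Section~\ref{sec:tools} reduces both theorems to the construction of a vertex-weighted digraph, which is carried out in Section~\ref{sec:main}. The remaining results are in Section~\ref{sec:further}. We first show that strong connectivity and large minimum degree do not restore the Erd\H{o}s--Sz\'ekely bound (Theorem~\ref{thm:strong}). We then turn to complexity. Under the conjecture, deciding whether a sink-free digraph has a quasi-kernel of size at most $n/2$ would have been trivial; the problem is in fact NP-complete (Theorem~\ref{thm:NP}).

\section{Graph operations and quasi-kernels}\label{sec:tools}

We describe two operations that convert weights into numbers of vertices. The ideas of this section are known, and we include the short proofs for completeness. We denote by $N^+[v]$ the set formed by $v$ and its out-neighbors, with a subscript when the digraph has to be specified. There is a directed path of length at most two from a vertex $v$ to a set $Q$ if and only if
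\begin{equation}\label{eq:reach}
N^+[v]\cap N^-[Q]\neq\varnothing .
\end{equation}
A quasi-kernel is thus a stable set satisfying~\eqref{eq:reach} for every $v$. Given weights $w$ on the vertices, $w(R)$ is the total weight of a set $R$.

\subsection{Substitution of tournaments}

Let $H$ be an oriented graph and let $(T_v)_{v\in V(H)}$ be disjoint non-empty tournaments. \emph{Substituting} them in $H$ consists in taking their union and adding, for each arc $(v,v')$ of $H$, all arcs from $T_v$ to $T_{v'}$. The result is an oriented graph $D$. We denote by $\pi\colon V(D)\to V(H)$ the map sending the vertices of $T_v$ to $v$. Ai, Liu, and Peng~\cite{ALP} used this operation, with directed triangles, in their study of the large quasi-kernel conjecture.

\begin{lemma}\label{lem:subst}
If $Q$ is stable in $D$, then $\pi(Q)$ is stable in $H$, has the same size as $Q$, and satisfies $\pi(N_D^-[Q])\subseteq N_H^-[\pi(Q)]$. If $Q$ is a quasi-kernel of $D$, then $\pi(Q)$ is a quasi-kernel of $H$.
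\end{lemma}

\begin{proof}
Two distinct vertices of $D$ whose images are equal or adjacent are themselves adjacent. Hence $\pi$ is injective on $Q$ and $\pi(Q)$ is stable. The image of an arc of $D$ is an arc or a single vertex of $H$, so $\pi$ does not increase directed distances. The two other assertions follow, since $\pi$ is onto.
\end{proof}

\subsection{Addition of pendant vertices}

The next lemma is the argument by which Spiro~\cite[Proposition~2.7]{Spiro} derived the large quasi-kernel conjecture from the small one.

\begin{lemma}\label{lem:pendant}
Let $D$ be obtained from a digraph $H$ by adding, for each $v\in V(H)$, a possibly empty set $L_v$ of new vertices, each of them incident to a single arc, which goes to $v$. Let $Q$ be a quasi-kernel of $D$. Then $Q_0=Q\cap V(H)$ is a quasi-kernel of $H$, and $L_v\subseteq Q$ for every $v\in V(H)\setminus N_H^-[Q_0]$.
\end{lemma}

\begin{proof}
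No arc of $D$ leaves $V(H)$, which gives the first assertion. A directed path of length one or two starting in $L_v$ ends in $N_H^+[v]$. If $v\notin N_H^-[Q_0]$, then this set is disjoint from $Q$, so every vertex of $L_v$ has to be in $Q$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:small} and~\ref{thm:large}}\label{sec:main}

Both theorems rest on the following proposition. The point is that $12998$ is less than half of $25997$.

\begin{proposition}\label{prop:core}
For every positive odd multiple $k$ of $145$, there is a strongly connected oriented graph $H$ with $8k$ vertices and stability number two, together with non-negative integer vertex weights $w$ of total $25997k$, such that every quasi-kernel $Q$ of $H$ satisfies
$$w(N^-[Q])\leq 12998k+4350 .$$
\end{proposition}

\subsection{The construction}

The vertex set of $H$ consists of eight \emph{classes} $U,S,X,Y,B,C,E,F$, each indexed by $\Z_k$. We write $U=\{u_i\colon i\in\Z_k\}$, $S=\{s_i\colon i\in\Z_k\}$, and so on. The weight of a vertex depends only on its class:
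$$
\begin{array}{c|cccccccc}
\text{class} & U & S & X & Y & B & C & E & F\\ \hline
\text{weight of each vertex} & 0 & 1500 & 1500 & 900 & 2300 & 2500 & 8598 & 8699
\end{array}
$$
These eight numbers add up to $25997$.

Let $I=\{1,\ldots,(k-1)/2\}\subseteq\Z_k$, so that $\{0\}$, $I$, and $-I$ partition $\Z_k$. Since $145=5\cdot29$ divides $k$, indices can be reduced modulo $5$ and modulo $29$. The arcs of $H$ are given by five rules. In the last one, a class is said to absorb another if each vertex of the former absorbs each vertex of the latter.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} Inside each class, the vertex of index $i$ absorbs the vertex of index $j$ if $j-i\in I$.
\item\label{R2} The vertex $u_i$ absorbs $s_j$ if $j-i\in I\cup\{0\}$; otherwise $s_j$ absorbs $u_i$.
\item\label{R3} The vertex $s_i$ absorbs $x_j$ if $j-i\equiv 0$, $1$, or $2\pmod 5$; otherwise $x_j$ absorbs $s_i$.
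\item\label{R4} The vertex $x_i$ absorbs $f_j$ if $j\equiv i\pmod{29}$; otherwise $f_j$ absorbs $x_i$.
\item\label{R5} The class $Y$ absorbs $U$ and $B$, the class $X$ absorbs $B$, the class $B$ absorbs $C$, and the class $C$ absorbs $X$ and $Y$. Each of $U,S,X,Y,B,C$ absorbs $E$, the class $E$ absorbs $F$, and $F$ absorbs each of $U,S,Y,B,C$.
\end{enumerate}
There is no other arc. Table~\ref{tab:arcs} summarizes the rules.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.3}
$$
\begin{array}{c|cccccccc}
  & U & S & X & Y & B & C & E & F\\ \hline
U & \half & \half & \cdot & 0 & \cdot & \cdot & 1 & 0\\
S & \half & \half & \tfrac35 & \cdot & \cdot & \cdot & 1 & 0\\
X & \cdot & \tfrac25 & \half & \cdot & 1 & 0 & 1 & \tfrac1{29}\\
Y & 1 & \cdot & \cdot & \half & 1 & 0 & 1 & 0\\
B & \cdot & \cdot & 0 & 0 & \half & 1 & 1 & 0\\
C & \cdot & \cdot & 1 & 1 & 0 & \half & 1 & 0\\
E & 0 & 0 & 0 & 0 & 0 & 0 & \half & 1\\
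F & 1 & 1 & \tfrac{28}{29} & 1 & 1 & 1 & 0 & \half
\end{array}
$$
\caption{For a vertex $v$ of the row class, the proportion of the column class contained in $N^-[\{v\}]$. An entry $\frac12$ stands for $(k\pm1)/2$ vertices, and all other entries are exact. A dot means that there is no arc between the two classes.}
\label{tab:arcs}
\end{table}

The digraph $H$ is an oriented graph. It is strongly connected: each vertex outside $E\cup F$ has an arc to $F$, each vertex of $S$ has arcs to all of $F$, each vertex of $F$ has arcs to all of $E$, and each vertex of $E$ has arcs to all vertices outside $E\cup F$.

\subsection{The stable sets of $H$}

We list the maximal stable sets, show that those of one type are not quasi-kernels, and evaluate all the others. The \emph{type} of a stable set is the list of the classes that it meets.

\begin{lemma}\label{lem:stable}
Every stable set of $H$ has at most two vertices, and lies in distinct classes. The types of the maximal stable sets are
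$$E,\quad F,\quad SY,\quad SC,\quad SB,\quad UC,\quad UB,\quad UX,\quad XY.$$
\end{lemma}

\begin{proof}
Each class is a tournament. Between two distinct classes, either all pairs of vertices are adjacent or none is, and the second case occurs exactly for the seven pairs of classes in the statement. These seven pairs involve every class except $E$ and $F$. It remains to see that they form no triangle. Each of them contains $S$, $U$, or $X$. The classes $Y,B,C$ non-adjacent to $S$ are pairwise adjacent. So are the classes $X,B,C$ non-adjacent to $U$, and so are the classes $U,Y$ non-adjacent to $X$.
\end{proof}

The tournament on $S\cup U$ is designed so that $u_i$ \emph{covers} $s_i$, in the classical sense of the theory of tournaments (see, e.g.,~\cite{Miller}): there is no directed path of length at most two from $u_i$ to $s_i$. The next lemma says that the rest of $H$ creates no such path, and none from $u_i$ to $B$ either.

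\begin{lemma}\label{lem:forbidden}
For all $i,j\in\Z_k$, we have $N^+[u_i]\cap N^-[\{s_i,b_j\}]=\varnothing$. In particular, no stable set of type $SB$ is a quasi-kernel.
\end{lemma}

\begin{proof}
The out-neighbors of $u_i$ are the vertices that absorb it. Rules~\ref{R1}, \ref{R2}, and~\ref{R5} thus give
$$N^+[u_i]=\{u_i\}\cup\{u_\ell,s_\ell\colon \ell-i\in -I\}\cup Y\cup F .$$
Apart from vertices of $X\cup E$, the vertex $s_i$ absorbs only the vertices $u_\ell$ and $s_\ell$ with $\ell-i\in I$. The vertex $b_j$ absorbs only vertices of $B\cup C\cup E$. Hence
$$N^-[\{s_i,b_j\}]\subseteq\{s_i\}\cup\{u_\ell,s_\ell\colon \ell-i\in I\}\cup X\cup B\cup C\cup E .$$
The two sets are disjoint because $\{0\}$, $I$, and $-I$ are pairwise disjoint. So~\eqref{eq:reach} fails for $v=u_i$ and $Q=\{s_i,b_j\}$.
\end{proof}

\begin{lemma}\label{lem:weights}
Every stable set $Q$ of $H$ that is not of type $SB$ satisfies $w(N^-[Q])\leq 12998k+4350$.
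\end{lemma}

\begin{proof}
A vertex of $S$ extends to a stable set of type $SY$, and a vertex of $B$ to one of type $UB$. By Lemma~\ref{lem:stable}, the set $Q$ is therefore contained in a maximal stable set that is not of type $SB$. As weights are non-negative, we may assume that $Q$ is maximal.

We count the vertices of $N^-[Q]$ in each class other than $U$, which has weight zero. The set $N^-[Q]$ is the union of the sets $N^-[\{v\}]$ for $v\in Q$, which are described by Table~\ref{tab:arcs}. For the types under consideration, there is only one case where two vertices of $Q$ both contribute to a class without either of them absorbing it entirely. This is the class $S$ when $Q=\{u_i,x_j\}$.

In that case, write $k=10r+5$. The vertex $x_j$ absorbs the $4r+2$ vertices of $S$ whose indices lie in two given residue classes modulo $5$. The vertex $u_i$ absorbs $(k+1)/2=5r+3$ vertices of $S$ with cyclically consecutive indices. At most $r+1$ of these lie in each of the three remaining residue classes. Hence
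$$|N^-[Q]\cap S|\leq(4r+2)+3(r+1)=\tfrac7{10}k+\tfrac32 .$$

We obtain the table below. In the column of a class, an entry $\frac12$ means $\frac12k+\frac12$ vertices of $N^-[Q]$, the entry $\frac7{10}$ means at most $\frac7{10}k+\frac32$ vertices, and any other entry $\lambda$ means exactly $\lambda k$ vertices.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccc}
\text{type of }Q & S & X & Y & B & C & E & F\\ \hline
E      & 0 & 0 & 0 & 0 & 0 & \half & 1\\
F      & 1 & \tfrac{28}{29} & 1 & 1 & 1 & 0 & \half\\
SY     & \half & \tfrac35 & \half & 1 & 0 & 1 & 0\\
SC,\ UC & \half & 1 & 1 & 0 & \half & 1 & 0\\
UB     & \half & 0 & 0 & \half & 1 & 1 & 0\\
XY     & \tfrac25 & \half & \half & 1 & 0 & 1 & \tfrac1{29}\\
UX     & \tfrac7{10} & \half & 0 & 1 & 0 & 1 & \tfrac1{29}
\end{array}
$$
Multiplying by the weights gives $w(N^-[Q])\leq\mu k+\nu$, with the following values.
$$
\renewcommand{\arraystretch}{1.3}
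\begin{array}{c|rcl|c}
\text{type of }Q & \multicolumn{3}{c|}{\mu} & \nu\\ \hline
E       & 4299+8699 &=& 12998 & 4299\\
F       & 1500+\tfrac{42000}{29}+900+2300+2500+4349.5 &<& 12998 & 4349.5\\
SY      & 750+900+450+2300+8598 &=& 12998 & 1200\\
SC,\ UC & 750+1500+900+1250+8598 &=& 12998 & 2000\\
UB      & 750+1150+2500+8598 &=& 12998 & 1900\\
XY      & 600+750+450+2300+8598+\tfrac{8699}{29} &<& 12998 & 1200\\
UX      & 1050+750+2300+8598+\tfrac{8699}{29} &<& 12998 & 3000
\end{array}
$$
The strict inequalities follow from $42000/29<1448.5$ and $8699/29<300$. In every row, $\mu\leq12998$ and $\nu\leq4350$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
We have already seen that $H$ is a strongly connected oriented graph with $8k$ vertices and total weight $25997k$. Its stability number is two by Lemma~\ref{lem:stable}. A quasi-kernel is not of type $SB$ by Lemma~\ref{lem:forbidden}, so Lemma~\ref{lem:weights} applies to it.
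\end{proof}

\begin{remark}
A stable set $Q$ of type $SB$ has $w(N^-[Q])>13898k$, well above half of the total weight. The class $U$ is there to rule out these sets. In return, it creates new stable sets, in which a vertex of $U$ absorbs half of $S$. The dangerous ones are those of type $UX$. However, two fifths of the vertices of $S$ absorbed by $u_i$ are already absorbed by $x_j$. Adding $u_i$ to $x_j$ therefore gains only about $\frac3{10}\cdot1500k=450k$, which is no more than what a vertex of $Y$ gains. The construction relies on this overlap, and the classes $C$, $E$, and $F$ serve to balance the values of the different types. Note that one vertex from each of $S,Y,X,U,C$ gives an induced cycle of length five, so the underlying graph of $H$ is not perfect.
\end{remark}

\subsection{Removing the weights}

From now on, we fix $k=145145=145\cdot1001$, and $H$ and $w$ are the digraph and the weights built above. Since $4350<k/10$, every quasi-kernel $Q$ of $H$ satisfies
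\begin{equation}\label{eq:bound}
w(N_H^-[Q])<12998.1\,k .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $t\geq100$ be an integer. Build $D$ from $H$ as in Lemma~\ref{lem:pendant}, with $|L_v|=t\,w(v)$ for every $v$. It is a sink-free oriented graph with
$$n=25997kt+8k\leq25997.08\,kt$$
vertices. Let $Q$ be a quasi-kernel of $D$ and let $Q_0=Q\cap V(H)$. Lemma~\ref{lem:pendant} and~\eqref{eq:bound} give
$$|Q|\geq t\,w\bigl(V(H)\setminus N_H^-[Q_0]\bigr)>12998.9\,kt .$$
As $(\frac12+10^{-5})\cdot25997.08<12998.8$, we get $|Q|>(\frac12+10^{-5})n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Let $t\geq10$ be an integer. Substitute in $H$ a tournament with $t\,w(v)$ vertices for each $v\notin U$, and a single vertex for each $v\in U$. The resulting oriented graph $D$ has $n=25997kt+k$ vertices. It contains an induced copy of $H$, so its stability number is two by Lemma~\ref{lem:subst}. Let $Q$ be a quasi-kernel of $D$. Lemma~\ref{lem:subst} and~\eqref{eq:bound} give
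$$|N_D^-[Q]|\leq t\,w\bigl(N_H^-[\pi(Q)]\bigr)+k<12998.2\,kt .$$
As $(\frac12-10^{-5})\cdot25997>12998.24$, we get $|N_D^-[Q]|<(\frac12-10^{-5})n$.
\end{proof}

\section{Connectivity, degrees, and complexity}\label{sec:further}

\subsection{Strongly connected counterexamples}

In the digraphs built for Theorem~\ref{thm:small}, most vertices have in-degree zero and out-degree one. Neither feature is needed.

\begin{theorem}\label{thm:strong}
For every integer $\delta\geq1$, there are arbitrarily large strongly connected oriented graphs, with all in-degrees and out-degrees at least $\delta$, in which every quasi-kernel has more than $(\frac12+10^{-5})n$ vertices.
\end{theorem}

\begin{proof}
Let $t\geq100\delta$ be an integer. Substitute in $H$ a tournament $T_v$ with $\delta$ vertices for each vertex $v$. For each $v\neq e_0$, add a set $L_v$ of $t\,w(v)$ new vertices and all arcs from $L_v$ to $T_v$. Let $L$ be the union of the sets $L_v$, and add all arcs from $T_{e_0}$ to $L$. The resulting digraph $D$ is an oriented graph, because no set $L_v$ is attached to $e_0$. Since $H$ is strongly connected, so is $D$, and all its in-degrees and out-degrees are at least $\delta$. It has $n\leq25997kt+8k\delta\leq25997.08\,kt$ vertices.

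Let $Q$ be a quasi-kernel of $D$. By Lemma~\ref{lem:subst}, the set $Q_0=\pi(Q\setminus L)$ is stable in $H$. We claim that it is not of type $SB$. Fix $i\in\Z_k$ and consider a directed path of length at most two from $T_{u_i}$ to $Q$. The set $L$ can be entered only from $T_{e_0}$, and $e_0\notin N_H^+[u_i]$. The path therefore avoids $L$, and its image under $\pi$ shows that $N_H^+[u_i]$ meets $N_H^-[Q_0]$. This holds for every $i$, so the claim follows from Lemma~\ref{lem:forbidden}. By Lemma~\ref{lem:weights}, we have $w(N_H^-[Q_0])\leq12998k+4350$.

Consider now a vertex $v\neq e_0$ of $H$ outside $N_H^-[Q_0]$. A directed path of length one or two starting in $L_v$ ends in a tournament $T_{v'}$ with $v'\in N_H^+[v]$, and such a tournament is disjoint from $Q$. Hence $L_v\subseteq Q$. Using $w(e_0)=8598$ and $4350+8598<k/10$, we get
$$|Q|\geq t\,(25997k-12998k-4350-8598)>12998.9\,kt ,$$
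and we conclude as in the proof of Theorem~\ref{thm:small}.
\end{proof}

\subsection{Deciding the existence of a small quasi-kernel}

Langlois, Meunier, Rizzi, and Vialette~\cite{Algo} proved that minimizing the size of a quasi-kernel is NP-hard. A single counterexample to the small quasi-kernel conjecture suffices to move this hardness to the threshold $n/2$.

\begin{theorem}\label{thm:NP}
Deciding whether a sink-free oriented graph has a quasi-kernel of size at most $n/2$ is NP-complete.
\end{theorem}

\begin{proof}
The problem is clearly in NP. Denote by $q(D)$ the minimum size of a quasi-kernel of $D$, and let $\eta(D)=2q(D)-|V(D)|$. The question is whether $\eta(D)\leq0$. The function $\eta$ is additive over disjoint unions and takes the value $-1$ on the directed triangle. Fix, once and for all, a digraph $D_0$ given by Theorem~\ref{thm:small}. Then $\eta_0=\eta(D_0)$ is a positive integer constant.

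We reduce from the NP-complete problem of deciding whether a graph $G$ has a vertex cover of size at most $r$, where $0\leq r\leq|V(G)|$~\cite{Karp}. Let $\tau$ be the minimum size of a vertex cover of $G$. Define a sink-free oriented graph $D_G$ as follows. Take the vertices of $G$, a directed triangle with arcs $(z_0,z_1)$, $(z_1,z_2)$, $(z_2,z_0)$, and the arcs $(v,z_0)$ for all $v\in V(G)$. For each edge $g=vv'$ of $G$, add two vertices $p_g,p'_g$ and the arcs $(p_g,p'_g)$, $(p'_g,v)$, $(p'_g,v')$.

We have $q(D_G)=\tau+1$. Indeed, a vertex cover of $G$ together with $z_1$ is a quasi-kernel of $D_G$. Conversely, a quasi-kernel $Q$ meets the triangle, since no arc leaves it, and it meets $\{p_g,p'_g,v,v'\}$ for each edge $g=vv'$. Deleting the vertex of the triangle from $Q$ and replacing each $p_g$ or $p'_g$ in $Q$ by an endpoint of $g$ gives a vertex cover of size at most $|Q|-1$.

Let $m=|V(D_G)|$. Let $D$ be the disjoint union of $D_G$, of $m$ copies of $D_0$, and of $m\eta_0-m+2(r+1)$ directed triangles. This sink-free oriented graph is built in polynomial time, and
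$$\eta(D)=\bigl(2(\tau+1)-m\bigr)+m\eta_0-\bigl(m\eta_0-m+2(r+1)\bigr)=2(\tau-r).$$
Hence $\eta(D)\leq0$ if and only if $\tau\leq r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGGYZ}
J.~Ai, S.~Gerke, G.~Gutin, A.~Yeo, and Y.~Zhou.
\newblock Results on the small quasi-kernel conjecture.
\newblock {\em Discrete Mathematics}, 346(7):113435, 2023.

\bibitem{AGLM}
J.~Ai, G.~Gutin, X.~Liu, and X.~Meng.
\newblock Small and large quasi-kernels: a weighted transfer theorem.
\newblock arXiv:2610.23487, 2026.

\bibitem{ALP}
J.~Ai, X.~Liu, and F.~Peng.
\newblock A variable version of the quasi-kernel conjecture.
\newblock arXiv:2406.04887, 2024.

\bibitem{BorosGurvich}
E.~Boros and V.~Gurvich.
\newblock Perfect graphs are kernel solvable.
\newblock {\em Discrete Mathematics}, 159:35--55, 1996.

\bibitem{ChvatalLovasz}
V.~Chv\'atal and L.~Lov\'asz.
\newblock Every directed graph has a semi-kernel.
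\newblock In {\em Hypergraph Seminar}, volume 411 of Lecture Notes in Mathematics, page 175. Springer, 1974.

\bibitem{Csaji}
G.~Cs\'aji.
\newblock Finding integral stable matchings is PPAD-complete: unimodular hypergraphs, network $b$-matchings, and kernels in perfect graphs.
\newblock arXiv:2611.28976, 2026.

\bibitem{Survey}
P.~L. Erd\H{o}s, E.~Gy\H{o}ri, T.~R. Mezei, N.~Salia, and M.~Tyomkyn.
\newblock On the small quasi-kernel conjecture.
\newblock arXiv:2307.04112, 2023.

\bibitem{ErdosSzekely}
P.~L. Erd\H{o}s and L.~A. Sz\'ekely.
\newblock Two conjectures on quasi-kernels.
\newblock Open problem no.~4 in {\em Fete of Combinatorics and Computer Science}, volume 20 of Bolyai Society Mathematical Studies. Springer, 2010.

\bibitem{HeardHuang}
S.~Heard and J.~Huang.
\newblock Disjoint quasi-kernels in digraphs.
\newblock {\em Journal of Graph Theory}, 58:251--260, 2008.

\bibitem{vanHulst}
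A.~van Hulst.
\newblock Kernels and small quasi-kernels in digraphs.
\newblock arXiv:2110.00789, 2021.

\bibitem{Karp}
R.~M. Karp.
\newblock Reducibility among combinatorial problems.
\newblock In {\em Complexity of Computer Computations}, pages 85--103. Plenum Press, 1972.

\bibitem{KLS}
A.~V. Kostochka, R.~Luo, and S.~Shan.
\newblock Towards the small quasi-kernel conjecture.
\newblock {\em Electronic Journal of Combinatorics}, 29(3):P3.49, 2022.

\bibitem{Algo}
H.~Langlois, F.~Meunier, R.~Rizzi, and S.~Vialette.
\newblock Algorithmic aspects of quasi-kernels.
\newblock arXiv:2107.03793, 2021.

\bibitem{Split}
H.~Langlois, F.~Meunier, R.~Rizzi, S.~Vialette, and Y.~Zhou.
\newblock Quasi-kernels in split graphs.
\newblock arXiv:2312.15519, 2023.

\bibitem{Miller}
N.~R. Miller.
\newblock A new solution set for tournaments and majority voting: further graph-theoretical approaches to the theory of voting.
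\newblock {\em American Journal of Political Science}, 24:68--96, 1980.

\bibitem{NSS}
T.~Nguyen, A.~Scott, and P.~Seymour.
\newblock Distant digraph domination.
\newblock {\em Electronic Journal of Combinatorics}, 33(1):P1.32, 2026.

\bibitem{PIM}
A.~Pass-Lanneau, A.~Igarashi, and F.~Meunier.
\newblock Perfect graphs with polynomially computable kernels.
\newblock {\em Discrete Applied Mathematics}, 272:69--74, 2020.

\bibitem{Rutschmann}
D.~Rutschmann.
\newblock Small and large quasi-kernels in general digraphs.
\newblock arXiv:2610.29659, 2026.

\bibitem{Spiro}
S.~Spiro.
\newblock Generalized quasikernels in digraphs.
\newblock arXiv:2404.07305, 2024.

\bibitem{SpiroEquiv}
S.~Spiro.
\newblock Equivalence of small and large quasi-kernels.
\newblock arXiv:2611.22881, 2026.

\bibitem{Step}
A step toward large and small quasi-kernel conjectures.
\newblock Preprint, arXiv:2612.16059, 2026.

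\end{thebibliography}

\end{document}
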